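\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\GS}{\operatorname{GS}}
\newcommand{\Lim}{\operatorname{Lim}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\dist}{\operatorname{dist}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\title[Zero temperature limits for analytic potentials]{Analytic potentials without a zero temperature limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for every expanding map of the circle there is a trigonometric polynomial whose equilibrium states do not converge as the temperature goes to zero. We obtain the same behaviour for the geometric potential of a real analytic expanding map, and for a set of four positive $2\times 2$ matrices.
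\end{abstract}

\maketitle

\section{Introduction and statement of the main result}

Let $T$ be an expanding map of the circle $\mathbb T=\mathbb R/\mathbb Z$, meaning a $C^1$-map with $T'>1$ everywhere, and let $f:\mathbb T\to\mathbb R$ be a Lipschitz function. For each $\beta\in\mathbb R$ exactly one $T$-invariant probability measure $\mu_\beta$ maximizes
$$
h(\mu)+\beta\int f\,d\mu ,
$$
where $h$ is the entropy, \cite{Bow}. It is the equilibrium state at inverse temperature $\beta$. An invariant probability measure which maximizes $\int f\,d\mu$ is a ground state. We write $\GS(f)$ for the set of ground states and $\Lim(f)$ for the set of weak* limit points of $\mu_\beta$ as $\beta\to\infty$. Then $\Lim(f)\subseteq\GS(f)$, and the zero temperature limit exists when $\Lim(f)$ is a single point.

Whether this limit exists is a basic question in ergodic optimization; see the survey \cite{J}. It does for potentials on a shift space that depend on finitely many coordinates, \cite{Br}, \cite{Le}. Van Enter and Ruszel found a chain of continuous spins for which it does not, \cite{ER}, and Chazottes and Hochman found a Lipschitz potential on the full shift, \cite{CH}. Further examples, among them spin chains with $C^\infty$-interactions, are given in \cite{CR1} and \cite{BGT}, and there are finite range examples on lattices of higher dimension, \cite{CH}, \cite{GST}.

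The one-dimensional examples just mentioned are made by prescribing the potential independently on an infinite sequence of shrinking sets, which cannot be done with an analytic function. Analyticity does restrict the ground states: when $T$ and $f$ are real analytic they all have entropy zero unless $f$ is cohomologous to a constant, \cite{GS}. Coronel and Rivera-Letelier obtained divergence for the geometric potential of certain quadratic-like maps, \cite{CR2}. These maps are analytic, but the potential is singular at a critical point, and the critical orbit is what causes the divergence. To our knowledge it has remained open whether the limit always exists when the map is uniformly expanding and both map and potential are analytic. We show that it can fail to exist even for a polynomial potential.

\begin{thm}\label{MAIN0}
Let $T$ be an expanding map of the circle. There are a trigonometric polynomial $f$ and two non-atomic ergodic measures $\nu_1,\nu_2$ with disjoint supports such that
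\begin{itemize}
\item $\GS(f)=\{s\nu_1+(1-s)\nu_2:\ 0\le s\le 1\}$ and
\item $\Lim(f)=\GS(f)$.
\end{itemize}
\end{thm}

\begin{cor}
There is a trigonometric polynomial whose equilibrium states for the doubling map $x\mapsto 2x$ have no zero temperature limit.
\end{cor}

The strategy has a parallel in Thomsen's work on ground states for flows on UHF algebras, \cite{Th1}; see also \cite{Th2}. He shows that the ground states are carried by the geodesics of a weighted Bratteli diagram, and he plants a prescribed diagram as the diagram of geodesics inside a larger one. The data at each level are chosen so that their effect is negligible on a given bounded range of $\beta$ and decisive at $\beta=\infty$. An analytic potential cannot be modified one level at a time, but its geodesics can. We plant two Sturmian systems, whose Bratteli diagrams are given by two sequences of partial quotients. Three real parameters suffice to realize the two sequences and to give the two systems the same energy, so we are free to choose the partial quotients level by level.

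Two ideas are borrowed. The coboundary in Lemma \ref{plant} is a version of Bousch's Sturmian condition, \cite{Bou}, \cite{BM}. That two sets of ground states can take turns, because their finite approximations alternately have the larger entropy, is the mechanism of \cite{CH}.

In the last section we treat two further classes with the same method. We construct a real analytic expanding map for which the equilibrium states of the geometric potential $-\log T'$ diverge. We also construct four positive $2\times2$ matrices whose equilibrium states diverge, so the convergence theorem of \cite{Br} and \cite{Le} does not extend from products of numbers to products of matrices. We have not estimated the degree of the polynomial in Theorem \ref{MAIN0}, and we do not know if its coefficients can be rational.

\section{Sturmian ground states on the shift with two symbols}

Let $\mathcal A$ be a finite alphabet and $\sigma$ the shift on $\Sigma=\mathcal A^{\{0,1,2,\dots\}}$. The set of sequences that begin with a word $w$ is denoted by $[w]$. A \emph{potential} is a function $\varphi:\Sigma\to\mathbb R$ for which there are $H>0$ and $\theta\in\,]0,1[$ such that $|\varphi(\omega)-\varphi(\omega')|\le H\theta^n$ when $\omega$ and $\omega'$ agree in the first $n$ coordinates. Set
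$$
S_n\varphi=\sum_{k=0}^{n-1}\varphi\circ\sigma^k,\qquad Z_n(\varphi)=\sum_{|w|=n}\ \sup_{[w]}e^{S_n\varphi},\qquad P(\varphi)=\lim_{n\to\infty}\frac1n\log Z_n(\varphi).
$$
The pressure $P(\varphi)$ is the maximum of $h(\mu)+\int\varphi\,d\mu$ over the invariant probability measures, and the maximum is attained at exactly one measure, \cite{Bow}. We define $\mu_\beta$, $\GS(\varphi)$ and $\Lim(\varphi)$ as in the introduction. Since entropy is bounded and upper semi-continuous, $\mu_\beta$ is continuous in $\beta$ and $\Lim(\varphi)\subseteq\GS(\varphi)$.

In the rest of this section the shift space is $\Omega=\{0,1\}^{\{0,1,2,\dots\}}$, ordered lexicographically. Given even integers $a_k\ge2$, $k\ge1$, define words by
$$
w_{-1}=1,\qquad w_0=0,\qquad w_k=w_{k-1}^{a_k}w_{k-2},
$$
and set $q_k=|w_k|$. This recursion is a Bratteli diagram with multiplicity matrices $\left(\begin{smallmatrix}a_k&1\\1&0\end{smallmatrix}\right)$. For $k\ge0$ the word $w_{k+1}$ begins with $w_kw_k$, so there is a sequence $c\in\Omega$ which begins with $w_kw_k$ for all $k\geq 0$. It is a characteristic Sturmian sequence. Put
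$$
I_c=\{\omega:\ 0c\le\omega\le1c\}=\{0x:\ x\ge c\}\cup\{1x:\ x\le c\}.
$$
We use the following classical facts; see \cite{BS}, \cite{AG} and Chapter 2 of \cite{Lo}. The interval $I_c$ contains $\sigma^nc$ for all $n\ge0$. There is exactly one invariant probability measure $\nu_c$ with $\nu_c(I_c)=1$, and it is ergodic and non-atomic.

By induction on $k\geq 0$ one sees that
\begin{equation}\label{swap}
\text{$w_kw_{k-1}$ and $w_{k-1}w_k$ differ precisely in their last two letters.}
\end{equation}

\begin{lemma}\label{period}
For $k\ge2$, every invariant probability measure $\mu$ on $\Omega$ satisfies $\mu([w_kw_{k-1}])\le (q_k-1)^{-1}$.
\end{lemma}
\begin{proof}
Set $W=w_kw_{k-1}$ and let $W^-$ be $W$ without its last two letters. The word $w_{k-1}w_k=w_{k-1}^{a_k+1}w_{k-2}$ has period $q_{k-1}$. It follows from \eqref{swap} that $W^-$ has period $q_{k-1}$ and that $W$ does not.

Suppose that $W$ has a period $n\le q_k-2$. Then $|W^-|\ge n+q_{k-1}$, so $W^-$ has period $\gcd(n,q_{k-1})$ by the theorem of Fine and Wilf, \cite{Lo}. Since $W$ has period $n$ and $|W^-|\geq n$, also $W$ has period $\gcd(n,q_{k-1})$. Hence it has period $q_{k-1}$, a contradiction. The sets $\sigma^{-l}[W]$, $0\le l\le q_k-2$, are therefore mutually disjoint.
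\end{proof}

We say that a potential $g$ on $\Omega$ is \emph{$c$-reduced} when $g=0$ on $I_c$ and there is a $\kappa\in\,]0,1[$ such that
$$
g(jx)\le-\kappa^{n+1}\quad\text{when } jx\notin I_c ,
$$
where $j\in\{0,1\}$ and $n$ is the length of the longest common prefix of $x$ and $c$. Then $\nu_c$ is the only ground state for $g$, and $0\le P(\beta g)\le\log2$ for $\beta\ge0$. The next lemma shows that the $k$'th level of the diagram is felt when $\log\beta$ is of the order $q_k$.

\begin{lemma}\label{levels}
Let $g$ be $c$-reduced. There is a $C>0$ such that for all large $k$,
\begin{enumerate}
\item $P(\beta g)\le 1/q_k$ when $\log\beta\ge Cq_k$, and
\item $P(\beta g)\ge(\log(a_k/2)-1)/q_k$ when $0\le\log\beta\le q_k/C$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1): Let $\mu$ be invariant. Its entropy is the conditional entropy of $\omega_0$ given $\sigma\omega$. Since $-\sum_jp_j\log p_j+\sum_jp_jb_j\le\log\sum_je^{b_j}$ for every probability vector $(p_j)$, we get
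$$
h(\mu)+\beta\int g\,d\mu\ \le\ \int\log\left(e^{\beta g(0x)}+e^{\beta g(1x)}\right)d\mu(x).
$$
The integrand is at most $\log2$. The word $w_kw_{k-1}$ is a prefix of $c$ of length at most $2q_k$. For $x\notin[w_kw_{k-1}]$, one of $g(0x)$ and $g(1x)$ is therefore $0$ and the other is at most $-\kappa^{2q_k}$. By Lemma \ref{period},
$$
P(\beta g)\le\frac{\log2}{q_k-1}+\exp\left(-\beta\kappa^{2q_k}\right).
$$
If $C\ge1-2\log\kappa$ and $\log\beta\ge Cq_k$, the last term is at most $\exp(-e^{q_k})$. This gives (1) for large $k$.

(2): Write $a=a_k$ and consider the words
$$
B_j=w_{k-1}^{\,j}\,w_{k-2}\,w_{k-1}^{\,a-j},\qquad a/2\le j\le a,
$$
all of length $q_k$. They are distinct. Indeed, $B_j=B_{j+l}$ with $l\ge1$ would give $w_{k-2}w_{k-1}^l=w_{k-1}^lw_{k-2}$, and the first $q_{k-1}+q_{k-2}$ letters of this identity contradict \eqref{swap}.

Let $y\in\Omega$ be a concatenation of words $B_j$, and set $n=aq_{k-1}/2$, so that $n\ge q_k/4$. Each of the displayed copies of $w_{k-2}$ in $y$ is preceded and followed by at least $a/2$ copies of $w_{k-1}$. Every subword of $y$ of length $n$ therefore occurs in $w_{k-1}^aw_{k-2}w_{k-1}^a$, which is a prefix of $w_kw_k$ and hence of $c$. Since $g$ vanishes on the orbit of $c$, we have $g\ge-H\theta^{q_k/4}$ on the orbit of $y$, where $H$ and $\theta$ are the constants of $g$. Counting the concatenations gives
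$$
P(\beta g)\ge\frac{\log(a/2)}{q_k}-\beta H\theta^{q_k/4}.
$$
If $C\ge-8/\log\theta$ and $\log\beta\le q_k/C$, then $\beta H\theta^{q_k/4}\le H\theta^{q_k/8}$, which is less than $1/q_k$ for large $k$.
\end{proof}

We now fix two sequences $(a^1_k)$ and $(a^2_k)$ for the rest of the paper. The corresponding lengths are denoted by $q^1_k,q^2_k$ and the corresponding Sturmian sequences by $c_1,c_2$. Set $a^1_1=a^2_1=2$, and for $k\ge2$ set
$$
(a^1_k,a^2_k)=\begin{cases}2^{k^2}\left(kq^2_{k-1},\ q^1_{k-1}\right)&\text{when $k$ is odd,}\\[2pt] 2^{k^2}\left(q^2_{k-1},\ kq^1_{k-1}\right)&\text{when $k$ is even.}\end{cases}
$$
Define $\beta_k$ by $\log\beta_k=\sqrt k\,\min\{q^1_k,q^2_k\}$.

\begin{prop}\label{alternate}
Let $g_i$ be $c_i$-reduced, $i=1,2$. For all large $k$,
$$
(-1)^{k+1}\left(P(\beta_kg_1)-P(\beta_kg_2)\right)\ge1/\beta_k .
$$
\end{prop}
\begin{proof}
By symmetry we may assume that $k$ is odd. Since $a^i_kq^i_{k-1}\le q^i_k\le2a^i_kq^i_{k-1}$ and $a^1_kq^1_{k-1}=ka^2_kq^2_{k-1}$, we have $k/2\le q^1_k/q^2_k\le2k$. Thus $\log\beta_k=\sqrt k\,q^2_k\le2q^1_k/\sqrt k$. For large $k$ we can apply (1) of Lemma \ref{levels} to $g_2$ and (2) to $g_1$, and obtain
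$$
P(\beta_kg_1)-P(\beta_kg_2)\ \ge\ \frac{(k^2-1)\log2-1-2k}{q^1_k}\ \ge\ \frac1{q^1_k}.
$$
Finally, $q^1_k\le2\sqrt k\log\beta_k\le2(\log\beta_k)^2\le\beta_k$ for large $k$.
\end{proof}

It remains to find reduced potentials among smooth functions. A \emph{branch system} on a compact interval $J$ consists of $C^1$-maps $\tau_0,\tau_1:J\to J$ and $F_0,F_1:J\to\mathbb R$ such that
\begin{itemize}
\item $0<\tau_j'\le1/20$, and $\max\tau_0(J)<\min\tau_1(J)$,
\item $|F_j'|\le3\delta$ and $F_0'-F_1'\ge\delta$ for some $\delta>0$ with $\delta|J|\le1/4$.
\end{itemize}
There is a unique map $\pi:\Omega\to J$ with $\pi(jx)=\tau_j(\pi(x))$, and it is strictly increasing. The potential of the system is $\Phi(jx)=F_j(\pi(x))$.

\begin{lemma}\label{plant}
Fix $c$ and $J$. To each branch system on $J$ one can assign numbers $m_0,m_1$ with the following properties.
\begin{enumerate}
\item $|m_j-F_j(\pi(c))|\le1$ for $j=0,1$.
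\item $m_0$ and $m_1$ depend continuously on $(\tau_0,\tau_1,F_0,F_1)$ in the $C^1$-topology.
\item If $m_0=m_1=m$, then $\Phi=m+g+\psi\circ\sigma-\psi$ for a potential $\psi$ and a $c$-reduced potential $g$.
\end{enumerate}
\end{lemma}
\begin{proof}
Set $\gamma=\pi(c)$. For $y\in J$ let $j(y)=1$ when $y<\gamma$ and $j(y)=0$ when $y\ge\gamma$. Put $R(y)=\tau_{j(y)}(y)$ and $b(y)=\tau'_{j(y)}(y)$, and define
$$
v(y)=\sum_{n=0}^\infty F'_{j(R^ny)}(R^ny)\prod_{l=0}^{n-1}b(R^ly),\qquad u(y)=\int_\gamma^yv .
$$
Then $|v|\le4\delta$, $|u|\le1$ and $v(y)=F'_{j(y)}(y)+b(y)v(Ry)$. Set
$$
G_j=F_j+u\circ\tau_j-u,\qquad m_j=G_j(\gamma)=F_j(\gamma)+u(\tau_j(\gamma)).
$$
Then (1) holds. The map $R$ is injective, so the $R$-orbit of $y$ avoids $\gamma$ for all but countably many $y$. For such $y$, each term in the series for $v(y)$ is continuous in the data at the given system. Hence (2) follows by dominated convergence.

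The functions $G_j$ are Lipschitz. The equation for $v$ shows that $G_1$ is constant to the left of $\gamma$ and that $G_0$ is constant to the right of $\gamma$. Almost everywhere,
$$
(G_0-G_1)'\ge\delta-2\cdot\tfrac{4\delta}{20}\ge\tfrac\delta2 .
$$
Assume that $m_0=m_1=m$ and set $g(jx)=G_j(\pi(x))-m$. Then $g=0$ on $I_c$, and
$$
g(jx)\le-\tfrac\delta2\,|\pi(x)-\pi(c)|\quad\text{when } jx\notin I_c .
$$
Let $\Delta$ be the distance between $\tau_0(J)$ and $\tau_1(J)$, and let $\lambda$ be the smallest value of $\tau_0'$ and $\tau_1'$. If the longest common prefix of $x$ and $c$ has length $n$, then $|\pi(x)-\pi(c)|\ge\Delta\lambda^n$. So $g$ is $c$-reduced with $\kappa=\min\{\lambda,\delta\Delta/2\}$, and (3) holds with $\psi=u\circ\pi$.
\end{proof}

\section{The main result}

We shall place two copies of $\Omega$ inside a full shift $\Sigma$. Let $v^i_j$, $i=1,2$, $j=0,1$, be four distinct words over $\mathcal A$ of the same length $N$. Define $\iota_i:\Omega\to\Sigma$ by $\iota_i(x)=v^i_{x_0}v^i_{x_1}\cdots$, and set
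$$
X_i=\bigcup_{l=0}^{N-1}\sigma^l\iota_i(\Omega).
$$
We say that $X_1$ and $X_2$ are \emph{$r$-separated} when
\begin{itemize}
\item the $2N$ sets $\sigma^l\iota_i(\Omega)$, $0\le l<N$, $i=1,2$, are mutually disjoint,
\item no word of length $r$ occurs in both $X_1$ and $X_2$, and
\item a word of length at least $r$ occurs in $X_1\cup X_2$ whenever all its subwords of length $r$ do.
\end{itemize}
For instance, four distinct letters give a $2$-separated pair with $N=1$.

Assume that $X_1$ and $X_2$ are $r$-separated. Let $U_i$ be the set of sequences whose first $r$ letters form a word occurring in $X_i$, and put $U=U_1\cup U_2$. A sequence whose orbit stays in $U$ belongs to $X_1\cup X_2$. The map
\begin{equation}\label{lift}
\tilde\mu\ \mapsto\ \frac1N\sum_{l=0}^{N-1}(\sigma^l\circ\iota_i)_*\tilde\mu
\end{equation}
is an affine bijection from the invariant probability measures on $\Omega$ onto those on $X_i$. We denote the image of $\nu_{c_i}$ by $\nu_i$. For a potential $\varphi$ on $\Sigma$, set
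$$
\Phi_i=(S_N\varphi)\circ\iota_i,\qquad p_i(\beta)=\tfrac1NP(\beta\Phi_i).
$$
Since $Z_{nN}(\beta\varphi)\ge Z_n(\beta\Phi_i)$, we have $P(\beta\varphi)\ge p_i(\beta)$.

Let $\var_n$ be the supremum of $|\varphi(\omega)-\varphi(\omega')|$ over those $\omega,\omega'\in U$ that agree in the first $n$ coordinates. For $M,K>0$ we call $\varphi$ \emph{$(M,K)$-confining} when
\begin{enumerate}
\item[(a)] $\varphi\le M$ on $\Sigma$ and $\varphi\ge-M$ on $U$,
\item[(b)] $\sum_{n\ge r}\var_n\le M$, and
\item[(c)] for every $\omega\notin U$ there is a $k\in\{0,1,\dots,r\}$ with $\varphi(\sigma^k\omega)\le-K$.
\end{enumerate}

\begin{lemma}\label{decouple}
There is a number $K_0=K_0(M,N,r)$, independent of the alphabet, with the following property. If $\varphi$ is $(M,K_0)$-confining, $\beta\ge\max\{1,\log\#\mathcal A\}$ and $\eta\ge0$, then
$$
P\left(\beta\varphi+\beta1_{\Sigma\setminus U}+\eta1_{U_2}\right)\ \le\ \max\{p_1(\beta),\,p_2(\beta)+\eta\}+e^{-\beta},
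$$
and the same holds with the indices $1$ and $2$ interchanged.
\end{lemma}
\begin{proof}
Let $\psi$ be the potential on the left-hand side and $p$ the maximum on the right-hand side. By (a) we have $-M\beta\le p_i(\beta)\le\log2+M\beta$.

Consider first an $\omega$ with $\omega,\sigma\omega,\dots,\sigma^{l-1}\omega\in U$. The first $l+r-1$ letters of $\omega$ are then those of a point $x=\sigma^e\iota_i(y)\in X_i$, where $0\le e<N$, and all the $l$ points lie in $U_i$. Set $n'=\lceil l/N\rceil+1$, so that $e+l\le n'N<l+2N$. By (b) and (a),
$$
S_l\varphi(\omega)\le S_l\varphi(x)+M\le S_{n'}\Phi_i(y)+(2N+1)M .
$$
The first $l$ letters of $\omega$ are determined by $i$, $e$ and the first $n'$ letters of $y$. By (a) and (b) the oscillation of $S_{n'}\Phi_i$ on a cylinder of length $n'$ is at most $(2r+1)M$. Hence $Z_{jn'}(\beta\Phi_i)\ge\left(e^{-(2r+1)M\beta}Z_{n'}(\beta\Phi_i)\right)^j$ for all $j$, and therefore
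$$
Z_{n'}(\beta\Phi_i)\le e^{(2r+1)M\beta}e^{n'Np_i(\beta)}\le e^{(2r+1)M\beta+2N(\log2+M\beta)}e^{lp_i(\beta)} .
$$
Summing over $i$ and $e$, we find a $C_1>0$ depending only on $M,N,r$ such that
\begin{equation}\label{run}
\sum_{|w|=l}\sup\left\{e^{S_l\psi(\omega)}:\ \omega\in[w],\ \ \omega,\dots,\sigma^{l-1}\omega\in U\right\}\le e^{C_1\beta}e^{lp},
\end{equation}
where the supremum of the empty set is $0$. Set $K_0=(r+1)(2M+C_1+3)$.

Now let $\omega$ be arbitrary and put $B=\{0\le k<n:\ \sigma^k\omega\notin U\}$. By (c) there are at least $\#B/(r+1)-r$ times $k<n$ with $\varphi(\sigma^k\omega)\le-K_0$. They all belong to $B$, because $K_0>M$. Thus
$$
\sum_{k\in B}\psi(\sigma^k\omega)\le\beta\left((M+1)\#B-\frac{K_0\,\#B}{r+1}+K_0r\right).
$$
The complement of $B$ in $\{0,\dots,n-1\}$ consists of at most $\#B+1$ intervals, and \eqref{run} applies to each of them. We sum over the sets $B$, the letters at the positions in $B$, and the words in the intervals. Using $e^{-p}\le e^{M\beta}$, we get
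$$
Z_n(\psi)\le e^{(K_0r+C_1)\beta}e^{np}\sum_B\left(\#\mathcal A\;e^{-2\beta}\right)^{\#B}\le e^{(K_0r+C_1)\beta}e^{np}\left(1+e^{-\beta}\right)^n .
$$
Hence $P(\psi)\le p+e^{-\beta}$.
\end{proof}

Let $Q=[-4,4]^3$. For $t=(t_1,t_2,t_3)\in Q$ we put $t_0=0$, and we number the pairs $(i,j)$ by $n(i,j)=2i+j-2\in\{0,1,2,3\}$. A family of potentials $\varphi_t$, $t\in Q$, is called \emph{admissible} when
\begin{itemize}
\item there is an $M$ such that every $\varphi_t$ is $(M,K_0(M,N,r))$-confining, and
\item for $i=1,2$, $(S_N\varphi_t)\circ\iota_i$ is the potential of a branch system $(\tau^i_0,\tau^i_1,F^i_0,F^i_1)$ on a fixed interval $J_i$, which depends continuously on $t$ in the $C^1$-topology and satisfies $|F^i_j-t_{n(i,j)}|\le1$.
\end{itemize}

\begin{prop}\label{criterion}
Every admissible family contains a potential $\varphi$ with
$$
\Lim(\varphi)=\GS(\varphi)=\{s\nu_1+(1-s)\nu_2:\ 0\le s\le1\}.
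$$
Its equilibrium states $\mu_{\beta_k}$ converge to $\nu_1$ along the odd $k$ and to $\nu_2$ along the even $k$.
\end{prop}
\begin{proof}
Apply Lemma \ref{plant} to the $i$'th branch system and the sequence $c_i$, and call the resulting numbers $m_{n(i,j)}(t)$. They are continuous in $t$, and $|m_n(t)-t_n|\le2$. The map
$$
t\mapsto\left(t_n-m_n(t)+m_0(t)\right)_{n=1}^3
$$
therefore takes $Q$ into itself, and it has a fixed point $t$ by Brouwer's theorem. There the four numbers $m_n(t)$ have a common value $m$. Set $\varphi=\varphi_t$. By Lemma \ref{plant}, $\Phi_i$ differs by a coboundary from $m+g_i$, where $g_i$ is $c_i$-reduced. In particular,
\begin{equation}\label{pressures}
Np_i(\beta)=\beta m+P(\beta g_i).
\end{equation}

Let $\mu$ be an invariant probability measure on $\Sigma$. Take $\eta=0$ in Lemma \ref{decouple}, divide by $\beta$ and let $\beta\to\infty$. This gives
$$
\int\varphi\,d\mu+\mu(\Sigma\setminus U)\le m/N .
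$$
If $\mu$ is carried by $X_i$ and corresponds to $\tilde\mu$ under \eqref{lift}, then $N\int\varphi\,d\mu=m+\int g_i\,d\tilde\mu$. This equals $m$ precisely when $\mu=\nu_i$. So the maximal integral is $m/N$, every ground state is carried by $X_1\cup X_2$, and $\GS(\varphi)$ is the segment between $\nu_1$ and $\nu_2$.

Let $k$ be large and odd, and set $\beta=\beta_k$ and $\eta=p_1(\beta)-p_2(\beta)$. By \eqref{pressures} and Proposition \ref{alternate} we have $\eta\ge1/(N\beta)$. The variational principle and Lemma \ref{decouple} show that
$$
P(\beta\varphi)+\eta\,\mu_\beta(U_2)\le P\left(\beta\varphi+\beta1_{\Sigma\setminus U}+\eta1_{U_2}\right)\le p_1(\beta)+e^{-\beta}\le P(\beta\varphi)+e^{-\beta}.
$$
Hence $\mu_{\beta_k}(U_2)\le N\beta_ke^{-\beta_k}$. All limit points are ground states, and $U_2$ is closed and open with $\nu_1(U_2)=0$ and $\nu_2(U_2)=1$. It follows that $\mu_{\beta_k}\to\nu_1$ along the odd $k$. In the same way $\mu_{\beta_k}\to\nu_2$ along the even $k$.

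The continuous function $\beta\mapsto\mu_\beta(U_1)$ therefore takes every value in $]0,1[$ for arbitrarily large $\beta$. Thus the whole segment is contained in $\Lim(\varphi)$.
\end{proof}

To pass to the circle, let $T$ be an expanding map of degree $d\ge2$. After a rotation of the coordinate we may assume that $T(0)=0$. The inverse branches $\xi_0,\dots,\xi_{d-1}:[0,1]\to[0,1]$, numbered from left to right, are increasing $C^1$-maps with $\xi_a'\le\theta$ for some $\theta<1$. For a word $w=b_0\cdots b_{n-1}$ over $\mathcal A=\{0,\dots,d-1\}$ we set $\xi_w=\xi_{b_0}\circ\cdots\circ\xi_{b_{n-1}}$.

Let $\Pi:\Sigma\to[0,1]$ be the coding map, determined by $\Pi(a\omega)=\xi_a(\Pi(\omega))$. As a map to $\mathbb T$ it is surjective, it intertwines $\sigma$ and $T$, and it identifies only sequences that are eventually constant. It preserves entropy, and every $T$-invariant measure lifts to $\Sigma$. For a Lipschitz function $f$ it therefore carries the equilibrium states and the ground states of $f\circ\Pi$ onto those of $f$.

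We can now prove Theorem \ref{MAIN0}, which we state again.

\begin{thm}\label{MAIN1}
For every expanding map $T$ of the circle there is a trigonometric polynomial $f$ such that $\Lim(f)=\GS(f)$, and this set is the segment between two non-atomic ergodic measures with disjoint supports.
\end{thm}
\begin{proof}
Choose $N\ge7$ with $\theta^N\le1/20$ and set
$$
v^1_j=11000\,j\,0^{N-6},\qquad v^2_j=11010\,j\,0^{N-6}.
$$
In a concatenation of these blocks, $11$ occurs only at the beginning of a block. A word of length $2N-1$ occurring in $X_i$ contains a whole block, so it determines $i$ and the positions of the blocks. It follows that $X_1$ and $X_2$ are $r$-separated with $r=2N$. No sequence in $X_1\cup X_2$ is eventually constant, so such a sequence is the only coding of its image under $\Pi$.

Put $\tau^i_j=\xi_{v^i_j}$ and $E_{n(i,j)}=\tau^i_j([0,1])$. The four words are distinct and end in $0$, so $E_0,\dots,E_3$ are mutually disjoint closed intervals in $]0,1[$. They are also disjoint from the compact set
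$$
Y=\bigcup_{i=1,2}\ \bigcup_{l=1}^{N-1}\Pi\left(\sigma^l\iota_i(\Omega)\right),
$$
since the sequences appearing here do not begin with $11$. Choose $\chi_0,\dots,\chi_3\in C^1(\mathbb T)$ that vanish on $Y$, such that
$$
\chi_0\left(\tau^i_j(y)\right)=(-1)^jy/4\quad\text{for } y\in[0,1] \text{ and all } i,j,
$$
and such that for $n=1,2,3$ the function $\chi_n$ is $1$ on $E_n$ and $0$ on the other three intervals. Set $f_t=\chi_0+\sum_{n=1}^3t_n\chi_n$.

We use the norm $\|e\|_{C^1}=\max\{\|e\|_\infty,\|e'\|_\infty\}$. There is an $M$ such that $(f_t+e)\circ\Pi$ satisfies (a) and (b) whenever $t\in Q$ and $\|e\|_{C^1}\le1$. Put $K=K_0(M,N,r)+M$.

Next we penalize the orbits that leave $U$. The compact set $\Pi(U)$ does not contain the fixed point $0\in\mathbb T$, because no constant word of length $r$ occurs in $X_1\cup X_2$. If $\omega\notin U$ and $\Pi(\omega)\in\Pi(U)$, then $\Pi(\omega)$ is an endpoint of an interval $\xi_w([0,1])$ with $|w|=r$, so $\Pi(\sigma^r\omega)=0$ in $\mathbb T$. The continuous function
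$$
\omega\mapsto\max_{0\le k\le r}\dist\left(\Pi(\sigma^k\omega),\Pi(U)\right)
$$
therefore has a positive lower bound $\epsilon$ on the compact set $\Sigma\setminus U$. Choose a smooth $\rho:\mathbb T\to[0,1]$ which is $0$ on $\Pi(U)$ and $1$ at all points of distance at least $\epsilon$ from $\Pi(U)$.

Let $t\mapsto e_t$ be any continuous map $Q\to C^1(\mathbb T)$ with $\|e_t\|_{C^1}\le1/(8N)$, and set
\begin{equation}\label{family}
\varphi_t=(f_t-K\rho+e_t)\circ\Pi .
\end{equation}
By the choice of $M$, $K$ and $\rho$, each $\varphi_t$ is $(M,K_0)$-confining. Moreover $(S_N\varphi_t)\circ\iota_i$ is the potential given by the maps $\tau^i_0,\tau^i_1$ on $[0,1]$ and the functions
$$
F^i_j(y)=(-1)^jy/4+t_{n(i,j)}+\sum_we_t(\xi_w(y)),
$$
where $w$ runs through the $N$ non-empty suffixes of $v^i_j$. The last sum has $C^1$-norm at most $1/8$. These data therefore form a branch system with $\delta=1/4$, and the family \eqref{family} is admissible.

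Finally, choose trigonometric polynomials $P_0,\dots,P_3$ within $C^1$-distance $1/(104N)$ of $\chi_0-K\rho$, $\chi_1$, $\chi_2$ and $\chi_3$, respectively. Then $(P_0+\sum_{n=1}^3t_nP_n)\circ\Pi$ has the form \eqref{family}. By Proposition \ref{criterion} there is a $t\in Q$ for which $f=P_0+\sum_{n=1}^3t_nP_n$ has the stated properties, the two measures being $\Pi_*\nu_1$ and $\Pi_*\nu_2$.
\end{proof}

Since the perturbation $e_t$ in \eqref{family} was arbitrary, the proof shows that the divergence is stable in families. Every continuous three-parameter family which is $C^1$-close to $f_t-K\rho$ contains a function without a zero temperature limit.

\section{On geometric potentials and products of matrices}

In this section $X_1$ and $X_2$ are always full shifts on two disjoint pairs of letters. Thus $N=1$, $r=2$, and $U$ consists of the sequences whose first two letters belong to the same pair.

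We begin with the potential $-\log T'$. Here the parameters have to be built into the map.

\begin{thm}\label{geometric}
There is a real analytic expanding map $T$ of the circle such that the equilibrium states of $-\beta\log T'$ do not converge as $\beta\to\infty$.
\end{thm}
\begin{proof}
Set $K_0=K_0(6,1,2)$, $J_1=[\frac18,\frac38]$ and $J_2=[\frac58,\frac78]$. Choose smooth functions $\rho_i:[0,1]\to[0,1]$ with $\rho_i=1$ on $J_i$, where $\rho_1$ is supported in $]0,\frac12[$ and $\rho_2$ in $]\frac12,1[$. Let $d\ge1000$ be a multiple of $16$, to be specified below, and choose from $\mathcal A=\{0,\dots,d-1\}$ the letters
$$
v^1_0=\tfrac{3d}{16},\qquad v^1_1=\tfrac{5d}{16},\qquad v^2_0=\tfrac{11d}{16},\qquad v^2_1=\tfrac{13d}{16}.
$$
Define a smooth $d$-periodic function $W_t$ on $\mathbb R$ by
$$
W_t(v^i_j+y)=\rho_i(y)\exp\left((-1)^jy/4+t_{n(i,j)}\right),\qquad y\in[0,1],
$$
and $W_t=0$ on the rest of $[0,d]$. Then $0\le W_t\le e^5$ and $\int_0^dW_t\le300$.

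Let $\widetilde W_t$ be a Fej\'er mean of $W_t$, of an order independent of $t$. It is a trigonometric polynomial of period $d$, with values in $[0,e^5]$ and with the same integral as $W_t$. Put $\lambda=10^{-4}$ and
$$
b_t=\frac1d\left(1-\lambda\int_0^dW_t\right),\qquad H_t(y)=b_ty+\lambda\int_0^y\widetilde W_t .
$$
Then $H_t$ is real analytic, $H_t(y+d)=H_t(y)+1$, $0<H_t'\le1/20$ and $|H_t(y)-y/d|\le0.03$. So $H_t^{-1}$ is the lift of a real analytic expanding map $T_t$ of degree $d$, with inverse branches $\xi_a(y)=H_t(a+y)$. The last estimate shows that the branches with letters $v^i_0$ and $v^i_1$ map $[0,1]$ onto disjoint subintervals of $J_i$, in this order.

With $\Pi_t$ the coding map of $T_t$, set
$$
\varphi_t(\omega)=-\log T_t'(\Pi_t(\omega))-\log\lambda=\log\left(\widetilde W_t\left(\omega_0+\Pi_t(\sigma\omega)\right)+b_t/\lambda\right).
$$
The additive constant does not affect the equilibrium states. We have $b_t/\lambda\le10^4/d$, and $W_t\ge e^{-5}$ on $v^i_j+J_i$. Recall that $K_0$ does not depend on $d$. By taking first $d$ and then the order of the Fej\'er mean large, we can therefore arrange the following for all $t\in Q$:
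\begin{itemize}
\item $\log(\widetilde W_t+b_t/\lambda)\le6$ everywhere, and this function is at most $-K_0$ at all points where $W_t=0$;
\item the function $F^i_j(y)=\log(\widetilde W_t(v^i_j+y)+b_t/\lambda)$ is within distance $1/8$ of $(-1)^jy/4+t_{n(i,j)}$ in $C^1(J_i)$.
\end{itemize}
The functions $F^i_j$ and the branches with letters $v^i_j$ then form branch systems on $J_i$ with $\delta=1/4$. They are continuous in $t$ and their potentials are $\varphi_t\circ\iota_i$. Conditions (a) and (b) hold with $M=6$.

To check (c), let $\omega\notin U$. If $\omega_k$ is none of the four chosen letters for $k=0$ or $k=1$, then $\varphi_t(\sigma^k\omega)\le-K_0$. Otherwise $\omega_0$ belongs to one pair, say the $i$'th, and $\omega_1$ to the other. Then $\rho_i(\Pi_t(\sigma\omega))=0$, so $\varphi_t(\omega)\le-K_0$.

The family is thus admissible, and Proposition \ref{criterion} provides a $t$ for which $\mu_\beta$ accumulates at both $\nu_1$ and $\nu_2$. The images of these measures on the circle are carried by $J_1$ and $J_2$, respectively, so they are distinct.
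\end{proof}

Next let $A_a$, $a\in\mathcal A$, be square matrices with positive entries. For an invariant probability measure $\mu$ on $\Sigma$, put
$$
\Lambda(\mu)=\lim_{n\to\infty}\frac1n\int\log\left\|A_{\omega_0}A_{\omega_1}\cdots A_{\omega_{n-1}}\right\|d\mu(\omega).
$$
The equilibrium state at inverse temperature $\beta$ is the unique maximizer of $h(\mu)+\beta\Lambda(\mu)$; cf.\ \cite{FL}.

\begin{thm}\label{matrices}
Let
$$
B_0=\begin{pmatrix}1&2\epsilon\\ \epsilon&2\epsilon^2+\epsilon^3\end{pmatrix},\qquad B_1=\begin{pmatrix}1&\epsilon\\ 2\epsilon&2\epsilon^2+\epsilon^3\end{pmatrix},\qquad V=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
$$
For every sufficiently small $\epsilon>0$ there is a $t\in Q$ such that the equilibrium states of
$$
A_0=B_0,\qquad A_1=e^{t_1}B_1,\qquad A_2=e^{t_2}VB_0V,\qquad A_3=e^{t_3}VB_1V
$$
do not converge as $\beta\to\infty$.
\end{thm}
\begin{proof}
We take $\{0,1\}$ and $\{2,3\}$ as the pairs of letters. Set $J=[0,3\epsilon]$, $b_j=(1+j)\epsilon$ and $y_j=(2-j)\epsilon$. For $z\in J$,
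\begin{align*}
B_j\binom1z&=(1+y_jz)\binom1{\tau_j(z)},&\tau_j(z)&=b_j+\frac{\epsilon^3z}{1+y_jz},\\
B_j\binom z1&=(z+y_j)\binom1{\hat\tau_j(z)},&\hat\tau_j(z)&=b_j+\frac{\epsilon^3}{z+y_j}.
\end{align*}
The maps $\tau_j$ and $\hat\tau_j$ take $J$ into $[b_j,b_j+\epsilon^2]\subseteq J$ and have Lipschitz constant at most $\epsilon$. By composing them we obtain a function $z:\Sigma\to[\epsilon,3\epsilon]$ and a potential $\varphi_t$ such that
$$
A_{\omega_0}\zeta(\sigma\omega)=e^{\varphi_t(\omega)}\zeta(\omega),
$$
where $\zeta(\omega)=\binom1{z(\omega)}$ when $\omega_0\in\{0,1\}$ and $\zeta(\omega)=\binom{z(\omega)}1$ otherwise. The entries of $\zeta$ lie in $[\epsilon,1]$. Hence $S_n\varphi_t(\omega)-\log\|A_{\omega_0}\cdots A_{\omega_{n-1}}\|$ is bounded uniformly in $n$ and $\omega$, and $\Lambda(\mu)=\int\varphi_t\,d\mu$. So the equilibrium states of the matrices are those of $\varphi_t$.

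With $j\in\{0,1\}$ the parity of $\omega_0$, we have
$$
\varphi_t(\omega)=\begin{cases}t_{\omega_0}+\log\left(1+y_jz(\sigma\omega)\right)&\text{when }\omega\in U,\\[2pt] t_{\omega_0}+\log\left(z(\sigma\omega)+y_j\right)\le4+\log(5\epsilon)&\text{when }\omega\notin U.\end{cases}
$$
For small $\epsilon$ this shows that $\varphi_t$ is $(5,K_0(5,1,2))$-confining. Furthermore $\varphi_t\circ\iota_i$ is the potential given by $\tau_0,\tau_1$ and $F^i_j(z)=t_{n(i,j)}+\log(1+y_jz)$. On $J$ we have $0\le(F^i_j)'\le2\epsilon$ and
$$
(F^i_0)'(z)-(F^i_1)'(z)=\frac\epsilon{(1+2\epsilon z)(1+\epsilon z)}\ge\frac{2\epsilon}3 .
$$
These data form a branch system with $\delta=2\epsilon/3$. The family is therefore admissible, and Proposition \ref{criterion} applies.
\end{proof}

\begin{example}
Proposition \ref{criterion} also applies to a spin chain with only two-body interactions. Let $\mathcal A=\{0,1,2,3\}$ with the pairs $\{0,1\}$ and $\{2,3\}$, and let $\bar a\in\{0,1\}$ be the parity of $a$. With $K=K_0(5,1,2)+5$, set
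$$
\varphi_t(\omega)=t_{\omega_0}-K\,1_{\Sigma\setminus U}(\omega)-\frac15\sum_{n=1}^\infty20^{1-n}\,\bar\omega_0\,\bar\omega_n .
$$
The three terms are an external field, a nearest neighbour repulsion between the two pairs of states, and an exponentially decaying pair repulsion. The potential is $(5,K_0(5,1,2))$-confining. Its branch systems are
$$
\tau_j(y)=j+y/20,\qquad F^i_j(y)=t_{n(i,j)}-jy/5
$$
on $[0,20/19]$, with $\delta=1/5$. Hence there is an external field for which the chain has no zero temperature limit. If the series is truncated after any finite number of terms, the limit exists for every field by \cite{Br}.
\end{example}

\end{document}
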